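\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{{\cal E}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}

\begin{document}

\title{Exact critical dynamics of a diluted spin model:\\
the Ising ferromagnet on a Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the critical dynamics of the Ising ferromagnet on a Bethe
lattice without any closure assumption. After a quench into the critical
region from a sufficiently magnetized state, the magnetization is proved
to follow a Landau equation whose kinetic coefficient is given by a
variational principle. This yields the $t^{-1/2}$ decay at the critical
point with its exact amplitude, and the full crossover on both sides of
the transition. The same coefficient fixes the divergence of the
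relaxation time, with amplitude ratio $1/2$. We also analyze all levels
of the approximation hierarchy of Semerjian and Weigt. Every level has
the exact exponents and strictly underestimates the amplitudes, and the
amplitudes converge to the exact ones. For Metropolis dynamics at
connectivity three, the amplitude of the relaxation time lies between
$3.273$ and $3.39$.
\end{abstract}

\section{Introduction}

The statics of the Ising ferromagnet on a Bethe lattice reduces to one
equation for a cavity field. Its dynamics admits no such reduction,
because the evolution of any local observable involves larger ones. This
difficulty has been approached from two directions.

The first consists in closing the equations approximately. Semerjian and
Weigt \cite{SW} introduced a hierarchy of closures, equivalent to the
replica symmetric form of dynamical replica theory \cite{CS}. Within its
lowest levels they found a relaxation time diverging as
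$|\beta-\beta_c|^{-1}$, with amplitude ratio $1/2$, and a critical decay
$t^{-1/2}$ of the magnetization and $t^{-1}$ of the energy. The amplitudes
change with the level, and the quality of the scheme was assessed by
simulations. Approximate and cavity master equations \cite{Gl,Au,MM} are
later developments in the same spirit.

The second direction is the rigorous study of mixing. Mixing is fast at
all temperatures above the transition \cite{MS}, and polynomial bounds
are known at criticality \cite{DLP,BD,CCYZ}. On critical random regular
graphs of $N$ sites the mixing time is at least of order $\sqrt N$
\cite{PS}, and there is recent progress on low-temperature ordering
\cite{LS,PaSo}. A cubic drift of the magnetization is classical for the
fully connected model \cite{LLP}, where the magnetization is itself a
Markov process. To our knowledge, no exact critical amplitude has been
obtained for the dynamics on the Bethe lattice, and the closures have not
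been controlled in the critical region.

Here we prove the critical laws of \cite{SW} for the true dynamics,
identify the exact amplitudes, and show that the hierarchy converges to
them. Variational bounds on relaxation times have a long history
\cite{Ha}. The idea of correcting a slow observable by local terms, and
the resulting type of formula for a mobility, come from the theory of
non-gradient systems \cite{Va,Sp}. The new ingredients are a spectral gap
for all homogeneous fluctuations other than the magnetization
(Lemma~\ref{gap}), and a bound on the distance from local equilibrium in
terms of the entropy production (Lemma~\ref{loc}).

Sec.~\ref{sec:model} recalls the model. The hierarchy and the results are
presented in Sec.~\ref{sec:obs}. Sec.~\ref{sec:lin} treats the kinetic
coefficient and the closures, and Sec.~\ref{sec:quench} the relaxation
from a non-equilibrium state. Open questions are collected in the last
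section.

\section{The model and its equilibrium behavior}
\label{sec:model}

Spins $\sigma_x=\pm1$ sit on the infinite tree of connectivity $K\ge3$,
with origin $0$, and we put $b=K-1$. As in \cite{SW}, the energy counts
unsatisfied edges. The reduced coupling is thus $J=\beta/2$, and we write
$\theta=\tanh J$. A spin with $u$ unsatisfied edges flips at rate
$c_x=W(u,\beta)$, where $W$ is positive, continuously differentiable in
$\beta$, and satisfies
\[
W(u,\beta)=W(K-u,\beta)\,e^{-\beta(K-2u)} .
\]
The generator is denoted by $\cL$. The rates are {\it monotone} if $W$ is
nondecreasing in $u$, as are the Glauber and Metropolis rates. The
dynamics then preserves stochastic order. For independent initial spins
and at any fixed time, this process is the $N\to\infty$ limit of the
dynamics on random regular graphs.

A state is {\it homogeneous} if it is invariant under all automorphisms of
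the tree. Let $\mu_h$ be the homogeneous Markov chain with edge marginal
proportional to $e^{J\sigma\sigma'+h\sigma+h\sigma'}$. With
$\varphi(h)={\rm artanh}(\theta\tanh h)$, it is a Gibbs state with reduced
external field and magnetization
\[
B=h-b\varphi(h),\qquad m=\tanh(h+\varphi(h)) .
\]
The critical point is at $b\theta=1$, i.e.\ $\beta_c=\ln(K/(K-2))$. To
leading order around it,
\begin{equation}
B\simeq-\alpha(\beta-\beta_c)m+gm^3,\qquad
\alpha=\frac{K-2}2,\qquad g=\frac{(K-1)(K-2)}{3K^2} .
\label{eos}
\end{equation}
Equilibrium corresponds to $B=0$, where we choose $h>0$ for
$\beta>\beta_c$. The susceptibility is
$\chi=(\partial B/\partial m)^{-1}$. At $\beta_c$ the energy density of
$\mu_h$ is
\begin{equation}
e=e_c-\tfrac14(K-2)m^2+O(m^4) .
\label{estat}
\end{equation}
We shall also use the {\it field dynamics}, whose rates $c^B_x$ are
obtained by multiplying the rates of flips $+\to-$ by $e^{-2B}$. It is
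reversible for $\mu_h$.

In all estimates $(\beta,h)$ lies in a small fixed neighborhood of
$(\beta_c,0)$, and $C,c$ are positive constants which may change from
line to line.

\section{Observables and approximation schemes}
\label{sec:obs}

\subsection{Decomposition into clusters}

Fix $\mu=\mu_h$. For an oriented edge $(p,x)$, let $\cO_{px}$ denote the
spins on the side of $p$. The other side is the {\it branch} of $x$. The
variable
\[
\xi_{px}=\sigma_x-\tanh(J\sigma_p+h)
\]
has zero mean given $\cO_{px}$. We write $D_xf$ for the value of $f$ at
$\sigma_x=+1$ minus its value at $\sigma_x=-1$.

A {\it cluster} is a finite subtree. For a cluster $S$ with $|S|\ge2$, let
$\cH_S$ consist of the functions of $\sigma_S$ whose $\mu$-average over
any one leaf of $S$, given the rest of $S$, vanishes. If $x$ is a leaf
attached to $p$, such a function satisfies $f=\frac12\xi_{px}D_xf$.

If a cluster $S'$ does not contain $S$, then the branch of some leaf of
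$S$ misses $S'$. Averaging over this branch shows that $\cH_S$ is
orthogonal to all functions of $S'$. Hence the spaces $\cH_S$ are
orthogonal to each other and to the single spins. Moreover every function
of a cluster is the sum of an affine function and of components in the
$\cH_S$ of its subclusters. This is a variant of the Hoeffding
decomposition, and follows by induction. For $|S|\ge3$ the averages $E_z$
over the leaves $z$ commute, $\prod_z(1-E_z)$ projects on $\cH_S$, and the
remainder is a sum of functions of smaller clusters. For an edge,
$\cH_S$ is the one-dimensional complement of the affine functions.

An {\it observable} is a formal sum $F=\sum_Sf_S$, invariant under
automorphisms, where $f_S$ depends on $\sigma_S$ and the clusters have
bounded size. An example is $M=\sum_x\sigma_x$. Its density in a
homogeneous state is $\langle F\rangle_\nu=\sum_{S\ni0}\nu(f_S)/|S|$. By
the mass transport principle on the tree, each term may equally well be
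shared among the sites of its cluster in any other invariant way.
Regrouping the terms gives
\[
F={\rm const}+a(F)\,M+\sum_SF_S,\qquad F_S\in\cH_S ,
\]
and we identify observables with the same decomposition. We call $F$
{\it fast} if only the last sum is present. Since $\partial_h\ln\mu_h$ is
affine in the spins on any cluster,
$a(F)=\partial_m\langle F\rangle_{\mu_h}$. We define
\[
(F,G)=\sum_{S\ni0}\frac{\mu(F_SG_S)}{|S|},\qquad
\cE(F,G)=\mu\big({\bf 1}_{\sigma_0=+}\,c_0^B\,D_0F\,D_0G\big),
\]
and $\|F\|^2=(F,F)$. Away from the critical point, the equilibrium
covariance per site is ${\rm Cov}(F,G)=\chi a(F)a(G)+(F,G)$.

Two identities will be used repeatedly. Subtracting from $\cL$ the
generator of the field dynamics, for which $\mu_h$ is stationary, gives
\begin{equation}
\langle\cL F\rangle_{\mu_h}=-\tfrac12(e^{2B}-1)\,\cE(M,F) .
\label{drift}
\end{equation}
When $B=0$, reversibility applied to each $G_S$ gives
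\begin{equation}
(G,\cL F)=-\cE(G,F)\qquad\mbox{for fast }G .
\label{ibp}
\end{equation}

Finally, $F=\sum f_S$ has {\it size} $\ell$ and {\it weight} $w$ if all its
clusters have at most $\ell$ sites and $\sum_{S\ni0}\|f_S\|_\infty\le w$.
Then $\cL F$ has size $\ell+K$ and weight $C\ell w$. A cluster has at most
$2^\ell$ subclusters, so the decomposition of $F$ has weight $C^\ell w$,
and $\|F\|\le C^\ell w$. For the same reason $a(F)$, $\cE(M,F)$,
$\|F\|^2$ and $\|\cL F\|^2$ are Lipschitz in $(\beta,h)$, with constant
$C^\ell(1+w)^2$.

\subsection{The hierarchy of closures}

Let $V_r$ be the space of observables whose clusters have diameter at most
$r+1$. At level $r$ one follows the densities of these observables, that
is, the law $P$ of the spins on a maximal cluster of diameter $r+1$.
Gluing such clusters along their overlaps by the Markov property extends
$P$ to a homogeneous state $\nu_P$. The closed equations are
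\begin{equation}
\frac d{dt}\langle F\rangle_{\nu_P}=\langle\cL F\rangle_{\nu_P},
\qquad F\in V_r .
\label{closure}
\end{equation}
The levels $r=0,1,2$ are the binomial, independent-neighbor and link
approximations of \cite{SW}.

We need two properties of this construction. First, it reproduces each
$\mu_h$. Second, on a large ball $\nu_P$ is a ratio of products of
marginals of $P$, so a variation of $\ln\nu_P$ is a sum of functions of
clusters of diameter at most $r+1$. Around $\mu_h$, the first variation of
$\nu_P$ therefore vanishes on every $\cH_S$ of larger diameter.

\subsection{Statement of the results}

The kinetic coefficient is defined at the critical point by
\begin{equation}
\Gamma=\inf\{\cE(F,F):\ a(F)=1\} .
\label{Gamma}
\end{equation}
Let $\Gamma_r$ be the same infimum over $V_r$, and put
$A=1/(\alpha\Gamma)$ and $A_r=1/(\alpha\Gamma_r)$. For $\beta\ne\beta_c$,
the exact relaxation time is the inverse spectral gap of the homogeneous
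fluctuations around equilibrium,
\begin{equation}
\tau=\sup_F\frac{{\rm Cov}(F,F)}{\cE(F,F)} .
\label{tau}
\end{equation}
As in \cite{SW}, the relaxation time $\tau_r$ of level $r$ is the longest
time scale of the linearization of (\ref{closure}).

\begin{theorem}
\label{thm1}
For any rates $W$ as above, the following holds.
\begin{itemize}
\item[(i)] $\Gamma>0$, and $0<\Gamma_r-\Gamma\le Ce^{-c\sqrt r}$ for all $r$.
\item[(ii)] For $\beta\neq\beta_c$, $\tau_r$ is nondecreasing in $r$ and
tends to $\tau$. Moreover
\[
\tau\underset{\beta\to\beta_c^-}{\sim}\frac A{\beta_c-\beta},\qquad
\tau\underset{\beta\to\beta_c^+}{\sim}\frac A{2(\beta-\beta_c)},
\]
and the same holds for $\tau_r$ with $A_r$ in place of $A$.
\item[(iii)] At $\beta_c$, a solution of level $r$ which converges to
equilibrium does so either exponentially fast or with
$m(t)^2\sim3K^2A_r/(4(K-1)t)$.
\end{itemize}
\end{theorem}

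The second result concerns the true dynamics, for which $m(t)$ denotes the
mean of $\sigma_0$ at time $t$.

\begin{theorem}
\label{thm2}
Let the rates be monotone. Let the initial state stochastically dominate
independent spins of some mean larger than $1/(K-1)$. Fix $\kappa\in\mathbb R$
and $s>0$, and set $\beta=\beta_c+\kappa/T$. Then
\begin{equation}
\lim_{T\to\infty}\sqrt T\,m(sT)=
\left[\frac{3K^2}{2(K-1)}\ \frac{\kappa}{1-e^{-2\kappa s/A}}\right]^{1/2},
\label{cross}
\end{equation}
extended by continuity to $\kappa=0$. In particular, at $\beta_c$,
\begin{equation}
m(t)\sim m_0\,t^{-1/2},\qquad m_0^2=\frac{3K^2A}{4(K-1)} .
\label{crit}
\end{equation}
At $\beta_c$ one also has $\limsup\sqrt t\,|m(t)|\le m_0$ for every initial
state, and $e(t)-e_c\sim-(K-2)m_0^2/(4t)$ for the all-plus initial state.
\end{theorem}

At level $0$ the minimizer in (\ref{Gamma}) is $M$, by spin-flip symmetry,
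so that $\Gamma_0=2\mu(c_0)$. Replacing $\Gamma$ by $\Gamma_0$ in these
formulas gives back the binomial predictions of \cite{SW}.

\section{The kinetic coefficient}
\label{sec:lin}

\subsection{A gap for the fast observables}

\begin{lemma}
\label{gap}
For every observable, $a(F)^2+\|F\|^2\le C\,\cE(F,F)$.
\end{lemma}

\begin{proof}
Norms $\|\cdot\|_2$ refer to $\mu$. Note that
$\|D_xF\|_2^2\le C\cE(F,F)$. For an oriented edge, let
\[
v_{px}=\sum D_xF_S ,
\]
the sum being over the clusters with $|S|\ge3$ which have $x$ as a leaf
attached to $p$. Its terms are orthogonal, since of two such clusters one
has a leaf, different from $x$, which is outside the other. The norm
$\|v\|_2$ is finite and independent of the edge. Sharing each $\mu(F_S^2)$
among the leaves of $S$ shows that the clusters with $|S|\ge3$ contribute
at most $C\|v\|_2^2$ to $\|F\|^2$.

Call children of $x$ its $b$ neighbors other than $p$. Let $\Phi$ be the
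sum of the $F_S$ over the clusters which contain $x$ and another neighbor
of $p$, but no grandchild of $x$. It has two properties.

First, $D_x\Phi$ is the conditional mean of $D_xF$ given $\cO_{px}$,
$\sigma_x$ and the children, minus its conditional mean given $\sigma_x$
and the neighbors of $x$. Indeed, averaging over a leaf at distance at
least two from $x$ commutes with $D_x$ and kills the corresponding term.
Thus $\|D_x\Phi\|_2\le\|D_xF\|_2$.

Second, for a child $y$, $D_y\Phi$ is the part of $v_{xy}$ coming from the
clusters which reach distance two from $x$ in the direction $p$ and in no
other. For fixed $y$, the $b$ possible choices of $p$ give disjoint
families of clusters, related by symmetry. Hence
\begin{equation}
\|D_y\Phi\|_2^2\le\|v\|_2^2/b .
\label{oneoverb}
\end{equation}

Now fix $\cO_{px}$. Let $E_{\sigma,q}$ be the average with
$\sigma_x=\sigma$ and independent children of mean $q$. The conditional law
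under $\mu$ has $q=q_\sigma=\tanh(J\sigma+h)$, so that
$v_{px}=E_{+,q_+}\Phi-E_{-,q_-}\Phi$. Put $2\delta=q_+-q_-$ and
$\pi_\sigma=\mu(\sigma_x=\sigma|\sigma_p)$. Cut $[q_-,q_+]$ at a point
$q_*$ into intervals $I_\sigma$ of length $2\delta\pi_\sigma$, with
$I_\sigma$ adjacent to $q_\sigma$. Interpolating in $q$ gives
\begin{equation}
v_{px}=E_{+,q_*}[D_x\Phi]+\delta\sum_y\sum_\sigma\frac{\pi_\sigma}{|I_\sigma|}
\int_{I_\sigma}dq\ E_{\sigma,q}[D_y\Phi] .
\label{interp}
\end{equation}
The first term has norm at most $C\|D_xF\|_2$. The function $D_y\Phi$
involves only $b-1$ children. By the Cauchy--Schwarz inequality,
\[
(E_{\sigma,q}[D_y\Phi])^2\le Q\,E_{\sigma,q_\sigma}[(D_y\Phi)^2],\qquad
Q=\max_{\sigma,\sigma_p}
\Big(1+\frac{4\delta^2\pi_\sigma^2}{1-q_\sigma^2}\Big)^{b-1} .
\]
Together with (\ref{oneoverb}), this bounds the squared norm of the second
term of (\ref{interp}) by $b\delta^2Q\|v\|_2^2$. At the critical point
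$\delta=1/b$, and
\[
b\delta^2Q=\frac1b\Big(1+\frac{b+1}{b^2(b-1)}\Big)^{b-1} .
\]
This equals $7/8$ for $b=2$, and is at most $e^{4/9}/3$ for $b\ge3$. It
stays below a constant smaller than one in a neighborhood of the critical
point. Therefore $\|v\|_2^2\le C\cE(F,F)$.

It remains to bound $a(F)$ and the edge component, which is
$\gamma\sigma_x\sigma_y$ plus an affine function of order $\gamma$. Take
the conditional mean of $D_0F$ given $\sigma_0$ and its neighbors. Only
clusters inside this star contribute, and those with $|S|\ge3$ have
already been bounded. What is left is
$2a(F)+\gamma(2\sum_{y\sim0}\sigma_y+O(1))$, where $O(1)$ does not depend
on the spins. Its norm is at least $c(|a(F)|+|\gamma|)$.
\end{proof}

\subsection{Approximate minimizers}

Let $\Gamma(\beta)$ be the infimum (\ref{Gamma}) in the equilibrium state at
$\beta$. If $a(F)=1$ and $G$ is fast, then (\ref{ibp}) and Lemma~\ref{gap}
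give
\[
\cE(F+G,F+G)\ge\cE(F,F)-2\|G\|\,\|\cL F\|+\|G\|^2/C .
\]
Consequently
\begin{equation}
\cE(F,F)-C\|\cL F\|^2\le\Gamma(\beta)\le\cE(F,F) .
\label{twosided}
\end{equation}

\begin{lemma}
\label{corr}
At the critical point, for each $n\ge1$ there is an odd observable
$F_n\in V_n$ of size $Cn$ and weight $(Cn)^n$ such that $a(F_n)=1$,
$\|F_n\|\le C$, and
\[
\|\cL F_n\|+|\cE(F_n,F_n)-\Gamma|+|\cE(M,F_n)-\Gamma|\le Ce^{-c\sqrt n} .
\]
\end{lemma}

\begin{proof}
At $\beta_c$ we have $B=O(m^3)$, so (\ref{drift}) shows that $\cL F$ is fast
for every $F$. By (\ref{ibp}) and Lemma~\ref{gap}, $-\cL$ is symmetric on
fast observables and bounded below by some $\lambda_0>0$. Let $\rho$ be the
spectral measure of $\cL M$ for its Friedrichs extension. It is supported
in $[\lambda_0,\infty)$. The bounds on size and weight give
$\int\lambda^{2n}d\rho=\|\cL^{n+1}M\|^2\le(C_1n)^{2n}$.

Let $\Lambda=C_2n$. Let $R_n$ be the Chebyshev polynomial of degree $n$ for
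the interval $[\lambda_0,\Lambda]$, normalized by $R_n(0)=1$. Then
$|R_n|\le2e^{-2n\sqrt{\lambda_0/\Lambda}}$ on this interval, and
$|R_n(\lambda)|\le(8\lambda/\Lambda)^n$ beyond it. Set $F_n=R_n(-\cL)M$.
For $C_2$ large,
\[
\|\cL F_n\|^2=\int R_n^2\,d\rho\le Ce^{-c\sqrt n}+(8C_1/C_2)^{2n}
\le Ce^{-c\sqrt n} .
\]
The roots of $R_n$ exceed $\lambda_0$, which gives the bound on the weight.
Also $\cL M\in V_1$, and each further factor $\cL$ adds at most one to the
diameter. The estimate on $\cE(F_n,F_n)$ follows from (\ref{twosided}), and
that on $\|F_n\|$ from Lemma~\ref{gap}. Finally,
$\cE(M,F_n)=\cE(F_n,F_n)+(F_n,\cL F_n)$ by (\ref{ibp}).
\end{proof}

\subsection{Relaxation times and convergence of the hierarchy}

We can now prove Theorem~\ref{thm1}.

{\it Part (i).} Lemma~\ref{gap} gives $\Gamma>0$, and Lemma~\ref{corr} the
upper bound on $\Gamma_r-\Gamma$. Suppose that $\Gamma_r=\Gamma$, and let
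$F\in V_r$ be a minimizer. Then $\cE(G,F)=0$ for all fast $G$, so
$\cE(M,F)=\Gamma$. Taking $G=\cL F$ in (\ref{ibp}) gives $\cL F=0$. But by
(\ref{drift}), $\langle\cL F\rangle_{\mu_h}\neq0$ for small $h\neq0$. This
is a contradiction.

{\it Part (ii).} By the second property of $\nu_P$, an infinitesimal
deviation from equilibrium at level $r$ changes every density
$\langle G\rangle$ by ${\rm Cov}(\Psi,G)$, for some $\Psi\in V_r$.
Differentiating (\ref{drift}) gives $\chi a(\cL F)=-\cE(M,F)$, and with
(\ref{ibp}) this yields ${\rm Cov}(\Psi,\cL F)=-\cE(\Psi,F)$. The
linearization of (\ref{closure}) thus reads
\[
\frac d{dt}{\rm Cov}(\Psi,F)=-\cE(\Psi,F),\qquad F\in V_r .
\]
This is the Rayleigh--Ritz scheme, and $\tau_r$ is the supremum (\ref{tau})
restricted to $V_r$. Hence $\tau_r$ increases to $\tau$.

Near the critical point, Lemma~\ref{gap} gives
\[
\frac\chi{\Gamma(\beta)}\le\tau\le\frac\chi{\Gamma(\beta)}+C .
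\]
Apply (\ref{twosided}) to $F_n/a(F_n)$ at inverse temperature $\beta$, let
$\beta\to\beta_c$, and then let $n\to\infty$. This shows that
$\Gamma(\beta)\to\Gamma$ from both sides. By (\ref{eos}), $\chi^{-1}$ is
asymptotic to $\alpha(\beta_c-\beta)$ in the paramagnetic phase and to
$2\alpha(\beta-\beta_c)$ in the ferromagnetic one. This proves the claim
for $\tau$. The same bounds hold within $V_r$, where continuity of the
minimum is a finite-dimensional statement.

{\it Part (iii).} Use as coordinates $m$ and the vector $\vec q$ of
deviations $\langle G\rangle_{\nu_P}-\langle G\rangle_{\mu_{h(m)}}$, where
$G$ runs over a basis of the fast observables of $V_r$. On $\vec q=0$ the
vector field is $O(m^3)$, by (\ref{drift}). The $\vec q$-block of the
Jacobian has negative eigenvalues, by (\ref{ibp}) and Lemma~\ref{gap}.
There is thus a one-dimensional center manifold with $\vec q=O(m^3)$, and
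every converging solution is exponentially close to a solution on it
\cite{Ca}.

Let $F$ be the minimizer in $V_r$. Then $(G,\cL F)=0$ for all fast
$G\in V_r$, so $\langle\cL F\rangle$ has no term linear in $\vec q$. On the
center manifold, $\langle F\rangle=m+O(m^2)$ and
$d\langle F\rangle/dt=-\Gamma_rgm^3+O(m^4)$. A nonzero solution therefore
has $m^2\sim1/(2\Gamma_rgt)$, as claimed. \qed

\subsection{Metropolis dynamics at connectivity three}

For $K=3$ the amplitude can be enclosed by hand. Here $\theta=1/2$ and
$\cE(F,F)=\frac58E_*[(D_0F/2)^2]$. The average $E_*$ gives weight $1/20$ to
each of the two aligned configurations of the neighbors of $0$, and $3/20$
to each of the other six. The remaining spins follow the Markov chain.

By symmetry we may take $F$ odd, with $a(F)=1$. Its components of diameter
two around a site $x$ are $\gamma_1\sigma_x\xi_{xy}\xi_{xy'}$ and
$\gamma_2\xi_{xy}\xi_{xy'}\xi_{xy''}$. Let $\omega\in\{3,-1\}$ be the sum
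of the three pair products of the neighbors of $0$. Given these neighbors,
the mean of $D_0F/2$ is
$1+\gamma_1(\omega+\frac34)-\gamma_2(\frac\omega2+\frac18)$. Put
$\Sigma=\frac32\gamma_1^2+\frac9{16}\gamma_2^2$ and
\[
P_\lambda=\tfrac1{10}\big(1+\tfrac{15}4\gamma_1-\tfrac{13}8\gamma_2\big)^2
+\tfrac9{10}\big(1-\tfrac14\gamma_1+\tfrac38\gamma_2\big)^2+3\lambda\Sigma .
\]
For $F\in V_1$ one has $\cE(F,F)=\frac58P_1$, and $\min P_1=920/941$. Thus
$A_0=16/5$ and $A_1=1882/575=3.273043\ldots$, which are the decimal values
tabulated in \cite{SW}.

For general $F$, consider the three functions $D_0\Phi$ of
Lemma~\ref{gap}, one for each neighbor $p$. Under $E_*$ they are orthogonal
to each other, to the above conditional mean, and to the rest of $D_0F$.
Write $\|v\|_2^2=4\Sigma+X$, where $X$ comes from the clusters of diameter
at least three. Only these enter $D_y\Phi$, so $\|D_y\Phi\|_2^2\le X/2$.

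Since $D_y\Phi$ involves one child, the integrand in (\ref{interp}) is
affine in $q$ and can be evaluated at the midpoint of $I_\sigma$. The
Cauchy--Schwarz inequality, applied jointly in $\sigma_x$ and this child,
then replaces $Q$ by $\sum_\sigma\pi_\sigma(1+\pi_\sigma^2/3)=55/48$. The
first term of (\ref{interp}) therefore has squared norm at least
\[
\Big(\sqrt{4\Sigma+X}-\sqrt{55X/96}\Big)^2\ge\tfrac{41}{96}\cdot4\Sigma .
\]
On the other hand $q_*=-\sigma_p/4$, and the same inequality bounds this
squared norm by $E_*[(D_0\Phi)^2]$ times
\[
10\big(\tfrac9{64}\big)^2+\tfrac{10}3\Big[2\big(\tfrac{15}{64}\big)^2
+\big(\tfrac{25}{64}\big)^2\Big]=\tfrac{3295}{3072} .
\]
Hence $\cE(F,F)\ge\frac58P_{0.39}$. Since $\min P_{0.39}>0.945$, we obtain
\begin{equation}
3.273<A<3.39 .
\end{equation}

\section{Relaxation from a non-equilibrium state}
\label{sec:quench}

We turn to Theorem~\ref{thm2}. The rates are now monotone,
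$\beta=\beta_c+\kappa/T$, and $T$ is large. Constants may depend on
$\kappa$, on the window of rescaled times, and on the parameter $\zeta$
introduced below.

\subsection{Two known results}

For a measure $\nu$, let $I_x(\nu)$ be the squared Hellinger distance
between $c_x\nu$ and its image under the flip of $\sigma_x$. On a finite
graph,
\[
I_x(\nu)=\sum_\sigma\Big(\sqrt{c_x(\sigma)\nu(\sigma)}
-\sqrt{c_x(\sigma^x)\nu(\sigma^x)}\Big)^2 ,
\]
with $\sigma^x$ the flipped configuration. For homogeneous $\nu$ we write
$\varepsilon(\nu)^2=I_0(\nu)$. Relative entropy is denoted by
$H(\cdot|\cdot)$.

The first result is that the Gibbs distribution $\pi$ in a cluster $S$, with
any boundary spins and $|B|\le1$, satisfies a logarithmic Sobolev inequality
with a uniform constant as long as $b\theta^2$ stays below one
\cite{MSW}. This covers a neighborhood of $\beta_c$. The uniformity in all
parameters can be read from \cite{CLV}. There the constant depends only on
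the degree, on a lower bound for the conditional single-spin probabilities,
and on an upper bound for the eigenvalues of the influence matrices under
all pinnings. On a tree the influences are at most $\theta^{d(x,y)}$, and
this matrix has norm at most $C\sum_j(j+1)(\theta\sqrt b)^j$.

We use two standard consequences. The dynamics in $S$ decreases
$H(\cdot|\pi)$ at least as fast as $e^{-ct}$. Moreover, by the Herbst
argument and the entropy inequality, for $B=0$ and any measure $\rho$ in
$S$,
\begin{equation}
|\rho(f)-\pi(f)|^2\le C\sum_{x\in S}\|D_xf\|_\infty^2\ \sum_{x\in S}I_x(\rho) .
\label{transport}
\end{equation}

The second result concerns {\it factors of i.i.d.}, that is, states obtained
from independent labels on the sites by a rule which commutes with the
automorphisms. In such a state, square-integrable functions of two subtrees
at distance $d\ge1$ have correlation coefficient at most $d\,b^{1-d/2}$
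\cite[Theorem~1.1]{BGHV}.

\subsection{The entropy production is small}

We study two reference quenches, and write $\nu_t$ for the state at time $t$:
\begin{itemize}
\item[(a)] the all-plus initial state, observed at times $t\ge s_0T$, with
$s_0>0$ fixed;
\item[(b)] the initial state $\mu_h$ with $h=\zeta/\sqrt T$, observed at
times $t\ge0$.
\end{itemize}
Here $\zeta$ is fixed and large. By (\ref{eos}), for $h\ge\zeta/\sqrt T$ the
field $B(h)$ is positive and $h$ is the only solution of
$x=B+b\varphi(x)$.

\begin{lemma}
\label{diss}
In both cases $\nu_t$ is a factor of i.i.d.\ and decreases stochastically
with $t$. On the stated time ranges, $0\le m(t)\le C/\sqrt T$ and
\[
\int\varepsilon(\nu_t)^2\,dt\le C\,T^{-2}\ln^2T .
\]
\end{lemma}

\begin{proof}
Let $m^B(t)$ be the magnetization of the field dynamics started from all
plus. As in \cite{MS}, freezing the spins to $+$ outside a ball only
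increases it. Let the ball have radius $R+1$, with $R=\lfloor c't\rfloor$
and $c'$ small. The initial relative entropy in it is at most $Cb^R$, so
its exponential decay and Pinsker's inequality give
\[
m^B(t)\le\tanh(B+K\varphi(x_R))+Ce^{-ct},
\]
where $x_0=B+bJ$ and $x_{j+1}=B+b\varphi(x_j)$.

For $B=0$ we have $x_{j+1}\le x_j(1+C/T-cx_j^2)$, hence
$x_{j+1}^{-2}\ge(1-C/T)x_j^{-2}+c$. So $x_j\le C/\sqrt j$ for
$1\le j\le T$ (cf.\ \cite{HK}), which bounds $m(t)$ in case (a). For
$B=B(h)$ with $h\ge\zeta/\sqrt T$ small, concavity of $\varphi$ and
$b\varphi'(h)\le1-ch^2$ give
\begin{equation}
0\le m^B(t)-m(h)\le Ce^{-ch^2t} .
\label{mB}
\end{equation}
In particular $\mu_h$ is the monotone limit of the field dynamics started
from all plus in the remote past. It is therefore a factor of i.i.d.\
(cf.\ \cite{BS}), and the graphical construction of the dynamics preserves
this property. The field dynamics dominates the true one, so in case (b)
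$\nu_t\le\mu_h$, and $\nu_t$ decreases with $t$. In case (a) the decrease
is immediate. In both cases $m(t)\ge0$, by comparison with a symmetric
initial state.

For the entropy bound, take $K$-regular graphs of $N$ sites with girth
tending to infinity. Let $\pi$ and $\pi^B$ be their Gibbs distributions
without and with field. Start the dynamics from all plus in case (a) and
from $\pi^B$ in case (b). Its law $\rho_t$ converges locally to $\nu_t$. In
case (b) this uses the uniqueness of the fixed point $h$. The usual entropy
balance \cite{Ho} gives $-\frac d{dt}H(\rho_t|\pi)\ge2\sum_xI_x(\rho_t)$.
Hellinger distances decrease under taking marginals and are the limits of
their finite marginal versions. By Fatou's lemma,
\begin{equation}
\int_{t_0}^\infty\varepsilon(\nu_t)^2dt\le
\liminf_{N\to\infty}\frac{H(\rho_{t_0}|\pi)}{2N} .
\label{balance}
\end{equation}
Since $\pi(e^{BM})\ge1$, every measure $\rho$ satisfies
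\begin{equation}
H(\rho|\pi)\le H(\rho|\pi^B)+B\rho(M) .
\label{shift}
\end{equation}
In case (b), with $t_0=0$, this bounds (\ref{balance}) by $Ch^4$.

In case (a), reversibility shows that $f=\ln(\rho_t/\pi)$ is an increasing
function of the spins, as in \cite{PW}. Let $\rho^B_t$ be the law of the
field dynamics from all plus. It dominates $\rho_t$, so the entropy
inequality gives
\[
H(\rho_t|\pi)=\rho_t(f)\le\rho^B_t(f)\le H(\rho_t^B|\pi) .
\]
Choose $h^2=C_3T^{-1}\ln T$ and $t=s_0T$, with $C_3$ large. By (\ref{mB}),
the monotone coupling of $\rho_t^B$ and $\pi^B$ has a density $d$ of
disagreements with $\limsup_Nd\le T^{-4}$. Their energies then differ by at
most $CNd$, and their entropies by at most $CN\sqrt d$, by Fano's
inequality. Hence $H(\rho^B_t|\pi^B)\le CN\sqrt d$. Now (\ref{shift})
bounds (\ref{balance}) by $C(T^{-2}+h^4)$.
\end{proof}

\subsection{Local equilibrium}

Given a homogeneous state $\nu$, choose $h$ so that $\mu_h$ has the same
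magnetization, and define the decomposition into clusters with respect to
this $\mu_h$. The distance between the two states is measured by
\[
U(\nu)=\big\|\,\nu[\xi_{px}\,|\,\cO_{px}]\,\big\|_{L^2(\nu)} .
\]

\begin{lemma}
\label{loc}
If $\nu$ is a factor of i.i.d., $k\ge1$ and $|\beta-\beta_c|\le1/k$, then
\begin{equation}
U(\nu)\le C\big(k\,\varepsilon(\nu)+e^{-ck}\big) .
\label{U}
\end{equation}
For every observable $F$ of size $\ell$ and weight $w$,
\begin{equation}
|\langle F\rangle_\nu-\langle F\rangle_{\mu_h}|\le
C\|F\|\,U+C^\ell w\,U^{3/2} .
\label{dev}
\end{equation}
\end{lemma}

\begin{proof}
Let $S_j$ be the part of the branch of $x$ within distance $j$ of $x$. Let
$f_j$ be the zero-field Gibbs average of $\sigma_x$ in $S_j$, given the
spins outside, and let $f_{-1}=\sigma_x$. Then
$f_j=\tanh(J\sigma_p+X^x_j)$, where
\[
X^x_0=J\sum_y\sigma_y,\qquad X^x_j=\sum_y\varphi(X^y_{j-1}),
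\]
and $y$ runs over the children of $x$.

Since $|\varphi'|\le\theta$, each of the $b^{j+1}$ spins at depth $j+1$
changes $f_j$ by at most $C\theta^j$. The Gibbs average of $f_j$ in
$S_{j+1}$ is $f_{j+1}$. Apply (\ref{transport}) to $\nu$ conditioned on the
outside of $S_{j+1}$. The average of each $I_z$ over this conditioning is
$\varepsilon^2$, and $|S_{j+1}|\le Cb^j$. Therefore
\[
\|\nu[f_j-f_{j+1}|\cO_{px}]\|_{L^2(\nu)}\le C(b\theta)^j\varepsilon .
\]
As $(b\theta)^k\le C$, summation gives
\begin{equation}
\|\nu[\sigma_x-f_k|\cO_{px}]\|_{L^2(\nu)}\le Ck\varepsilon .
\label{tele}
\end{equation}

Next we show that the standard deviation $\Delta_j$ of $X_j^x$ under $\nu$
decays exponentially. At $\beta_c$ the iterates of $b\varphi$ decrease to
zero. So for any $\eta>0$ there is a $j_0$ such that $|X_j|\le\eta$ for all
$j\ge j_0$ and all $\beta$ close enough to $\beta_c$. On $[-\eta,\eta]$ the
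function $\psi(X)=\theta X-\varphi(X)$ has Lipschitz constant $C\eta^2$.
Iterating the recursion $i$ times,
\[
X_j^x=\theta^i\sum_{{\rm depth}(z)=i}X^z_{j-i}
-\sum_{l=1}^i\theta^{l-1}\sum_{{\rm depth}(z)=l}\psi(X^z_{j-l}) .
\]
By the correlation bound of \cite{BGHV}, the first sum has variance at most
$Ci^2b^i\Delta_{j-i}^2$. Hence, for $j\ge j_0+i$,
\[
\Delta_j\le Ci\big[(b\theta^2)^{i/2}+\eta^2\max(1,b\theta)^i\big]
\max_{1\le l\le i}\Delta_{j-l} .
\]
Choose $i$ large and then $\eta$ small, so that the prefactor is at most
$1/2$. Then $\Delta_k\le Ce^{-ck}$.

Let $\bar X=\nu(X_k^x)$, which is bounded. With (\ref{tele}), we have shown
that $\nu[\sigma_x|\cO_{px}]$ is within $C(k\varepsilon+e^{-ck})$ of
$\tanh(J\sigma_p+\bar X)$ in $L^2(\nu)$. Taking averages,
$m=\nu(\tanh(J\sigma_p+\bar X))$ up to the same error. This equation holds
exactly with $h$ in place of $\bar X$, because $\sigma_p$ has the same law
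under $\nu$ and $\mu_h$. Its right-hand side has derivative at least $c$ in
$\bar X$. So $|\bar X-h|\le C(k\varepsilon+e^{-ck})$, and (\ref{U}) follows.

For (\ref{dev}), share each $F_S$ equally among the $n_S$ leaves of $S$.
Since the magnetizations agree,
\[
\langle F\rangle_\nu-\langle F\rangle_{\mu_h}=K\,\nu(\xi_{px}\hat v),
\qquad\hat v=\sum_S\frac{D_xF_S}{2n_S},
\]
where $S$ runs over all clusters having $x$ as a leaf attached to $p$. The
function $\hat v$ depends only on $\cO_{px}$, so the right-hand side is at
most $KU\nu(\hat v^2)^{1/2}$ in absolute value. By orthogonality,
$\mu_h(\hat v^2)\le C\|F\|^2$. Revealing the spins of a cluster of at most
$2\ell$ sites one at a time shows that $\nu$ and $\mu_h$ are within
$2\ell U$ on it in total variation. Hence
$\nu(\hat v^2)\le C\|F\|^2+C^\ell w^2U$.
\end{proof}

\subsection{The Landau equation}

Consider either reference quench, on a bounded window of $s=t/T$. Take
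$k=\lceil C\ln T\rceil$ in Lemma~\ref{loc}, so that $e^{-ck}\le T^{-2}$.
With Lemma~\ref{diss} and H\"older's inequality, $U=U(\nu_t)$ satisfies
\begin{equation}
\int U^2dt\le\frac{C\ln^4T}{T^2},\qquad
\int U\,dt\le\frac{C\ln^2T}{\sqrt T},\qquad
\int U^{3/2}dt\le T^{-5/4+o(1)} .
\label{intU}
\end{equation}

The middle bound exceeds the scale $T^{-1/2}$ of the magnetization by a
logarithmic factor. This is why we follow a corrected observable instead of
$M$. Let $F=F_n$ be given by Lemma~\ref{corr}, with
$n=\lfloor\sqrt{\ln T}\rfloor$. For $F$ and $\cL F$, all factors $C^\ell$
and $w$ are then $T^{o(1)}$. The current parameters $(\beta,h)$ are within
$CT^{-1/2}$ of the critical point. The Lipschitz bounds of
Sec.~\ref{sec:obs} therefore give, at these parameters,
\[
a(F)=1+o(1),\qquad\|F\|\le C,\qquad\cE(M,F)=\Gamma+o(1),\qquad
\|\cL F\|\le C\eta_T,
\]
where $\eta_T=\exp(-c(\ln T)^{1/4})$ is smaller than any power of
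$1/\ln T$. Since $F$ is odd, also $\langle F\rangle_{\mu_h}=m(1+o(1))$.

Now $\frac d{dt}\langle F\rangle_{\nu_t}=\langle\cL F\rangle_{\nu_t}$
exactly, and $B(m)=O(T^{-3/2})$. Equations (\ref{drift}) and (\ref{dev})
yield
\begin{equation}
\Big|\frac d{dt}\langle F\rangle_{\nu_t}+\Gamma B(m(t))\Big|\le
o(T^{-3/2})+C\eta_TU+T^{o(1)}U^{3/2} .
\label{main}
\end{equation}
By (\ref{intU}), the time integral of the right-hand side is $o(T^{-1/2})$.

Put $\hat m_T(s)=\sqrt T\,m(sT)$ and
$\hat f_T(s)=\sqrt T\langle F\rangle_{\nu_{sT}}$. From (\ref{main}) and
(\ref{eos}), uniformly on the window,
\[
\hat f_T(s)-\hat f_T(s')=
\Gamma\int_{s'}^s\big(\alpha\kappa\,\hat m_T-g\,\hat m_T^3\big)+o(1) .
\]
From (\ref{dev}) and (\ref{intU}), $\hat f_T-\hat m_T\to0$ in $L^1(ds)$.
The functions $\hat m_T$ are bounded and nonincreasing, so every sequence
has a subsequence converging pointwise to some $\hat m$. Along it,
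$\hat f_T$ converges uniformly to a continuous function equal to $\hat m$
almost everywhere. By monotonicity the two agree inside the window. Thus
\begin{equation}
\frac{d\hat m}{ds}=\Gamma\big(\alpha\kappa\,\hat m-g\,\hat m^3\big) .
\label{landau}
\end{equation}

In case (b), $U=0$ at $t=0$, so $\hat f_T(0)\to\zeta K/b$. The limit is then
the solution $\hat m_\zeta$ of (\ref{landau}) with this initial value. In
case (a), a diagonal argument shows that any subsequential limit solves
(\ref{landau}) on $(0,\infty)$. It lies above $\hat m_\zeta$ for every large
$\zeta$, so it diverges as $s\to0$. There is only one such solution,
\[
\hat m(s)^2=\frac{\alpha\kappa/g}{1-e^{-2\Gamma\alpha\kappa s}},
\]
which is (\ref{cross}). It is also the limit of $\hat m_\zeta$ as
$\zeta\to\infty$.

When the spins of $\mu_h$ are revealed outwards from the origin, their
conditional means are at most $\tanh(J+h)$, which tends to $1/(K-1)$. Any
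initial state allowed in Theorem~\ref{thm2} thus lies between $\mu_h$ and
all plus, for each fixed $\zeta$ and large $T$. This proves (\ref{cross}),
and (\ref{crit}) is the case $\kappa=0$, $s=1$. The bound for arbitrary
initial states follows by comparison with all plus and all minus.

\subsection{Algebraic relaxation of the energy}

Let $\beta=\beta_c$ and start from all plus. By the first bound in
(\ref{intU}), there are times $t_1\in[T-\ln^6T,T]$ and
$t_2\in[T,T+\ln^6T]$ at which $U\le C/(T\ln T)$. By (\ref{dev}), at these
times the energy and $\langle F\rangle$ equal their values in $\mu_h$ up to
$o(1/T)$.

We have $\int_{t_1}^{t_2}U\,dt\le CT^{-1}\ln^5T$ and
$\int_{t_1}^{t_2}U^{3/2}dt\le T^{-3/2+o(1)}$. So (\ref{main}) shows that
$\langle F\rangle$ changes by $o(1/T)$ between $t_1$ and $t_2$. Since
$a(F)=1+o(1)$, it follows that $m(t_1)-m(t_2)=o(1/T)$. The states decrease
stochastically in time, and their monotone coupling gives
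\[
|e(T)-e(t_1)|\le C\big(m(t_1)-m(t_2)\big)=o(1/T) .
\]
With (\ref{estat}) and (\ref{crit}), we obtain
$e(T)-e_c=-(K-2)m_0^2/(4T)+o(1/T)$. This completes the proof of
Theorem~\ref{thm2}. \qed

\section{Conclusions and outlook}

In the critical region the dynamics on the Bethe lattice reduces to the
single equation (\ref{landau}). The microscopic rates enter only through
the coefficient $\Gamma$. This explains why the closures of \cite{SW} give
the right exponents and amplitude ratio: they replace (\ref{Gamma}) by a
minimum over a finite-dimensional space. It also explains the observation
made there that the relaxation times grow from the binomial to the
independent-neighbor approximation, and are slightly larger still in
simulations.

Some questions remain open. For independent initial spins with a bias
between $0$ and $1/(K-1)$, we have proved only the upper bound in
(\ref{crit}). Theorem~\ref{thm2} also requires monotone rates, which
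Theorem~\ref{thm1} does not. Finally, Lemma~\ref{gap} relies on the symmetry
between the branches at a site. Extending it to fluctuating connectivities
or random couplings would be a first step towards exact amplitudes in
disordered diluted models.

\end{document}
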